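\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\vol}{{\rm vol}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\co}{{\rm c}}

\begin{document}

\title{The volume lower bound for Kashaev invariants of hyperbolic links with a probe}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The optimistic limit of the Kashaev invariant of a hyperbolic link gives its volume. It is a formal critical value, and it is known to govern the true growth of the invariant only for special links.

We prove that, for every hyperbolic link, the volume is a lower bound for the true growth, provided that an auxiliary link from a fixed finite list is added with the two-dimensional color. The proof rests on an exact bilinear identity between the Turaev--Viro state sum and an exponentially small state integral. It also gives the corresponding bound in the Chen--Yang conjecture for every orientable cusped hyperbolic 3-manifold.
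\end{abstract}

\section{Introduction}\label{sec1}

Let $L$ be a hyperbolic link and $\langle L\rangle_N$ its $N$-th Kashaev invariant. The volume conjecture \cite{Kashaev} predicts
\begin{equation}\label{VC}
\lim_{N\to\infty}\frac{2\pi}{N}\log|\langle L\rangle_N|=\vol(L).
\end{equation}
If the state sum for $\langle L\rangle_N$ is formally replaced by an integral, the saddle point method suggests a value for this limit, called the {\it optimistic limit}. Extending work of Yokota \cite{Yokota}, Cho, Kim and Kim \cite{CKK} attached a potential function to any diagram of $L$. They showed that each solution ${\bf z}$ of its critical point equations gives a representation $\rho_{\bf z}$, and that the corrected critical value satisfies $\im V_0({\bf z})=\vol(\rho_{\bf z})$. When solutions exist, the largest of these numbers is $\vol(L)$.

This does not show that the critical point contributes, because the state sum oscillates and might cancel to something much smaller. Such cancellation has been excluded one family at a time, for example for Whitehead chains \cite{vdV}, knots with few crossings \cite{Ohtsuki}, and families of twist and double twist knots \cite{CZ,JM}. The situation is similar for the conjecture of Chen and Yang \cite{CY}; see \cite{Shen,MWYY} for recent cases. In this article we give one argument against cancellation that applies to all hyperbolic links.

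We use the Kauffman bracket with variable $A$, and the {\it color} $k$ means the Jones--Wenzl projector on $k$ strands. A {\it probe} is a framed link $\gamma\subset\mathbb S^3\backslash L$, possibly empty, with color $1$. Put
$$\langle L;\gamma\rangle_N:=\left.\frac{\langle L_{N-1}\cup\gamma\rangle}{\langle O_{N-1}\rangle}\right|_{A=\exp(\pi i/2N)},$$
where $O$ is the unknot, subscripts are colors, and the quotient is taken before specializing $A$. The framing of $L$ affects only the phase. By Murakami and Murakami \cite{MM}, we have $|\langle L;\emptyset\rangle_N|=|\langle L\rangle_N|$. These invariants are the subject of the {\it length conjecture} of Agarwal, Gang, Lee and Romo \cite{AGLR}; see also \cite{PR}. It predicts that $\langle L;\gamma\rangle_N/\langle L;\emptyset\rangle_N$ has a finite limit, determined by the hyperbolic holonomy of $\gamma$. Thus a fixed probe is not expected to increase the growth rate.

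In Section \ref{sec2} we study the difference equations of the quantum $6j$-symbol and a second, exponentially small solution of them. In Section \ref{sec3} we pair the two solutions over a whole triangulation. We also construct the following triangulation.

\begin{pro}\label{pro1}
For a hyperbolic link $L$, there is a triangulation of $\mathbb S^3$ with all vertices on $L$, in which each component of $L$ consists of two edges, with the following property. The three pairs of opposite edges of each tetrahedron carry nonnegative angles with sum $\pi$, the total angle at each edge not in $L$ is $2\pi$, and the ideal tetrahedra with these angles have total volume $\vol(L)$.
\end{pro}

Our main result is the following.

\begin{thm}\label{thm1}
For every hyperbolic link $L$ there are a finite set $\mathcal G$ of probes and a constant $C$ such that
$$\max_{\gamma\in\mathcal G}|\langle L;\gamma\rangle_N|\ \ge\ N^{-C}\exp\left(\frac{N}{2\pi}\vol(L)\right)$$
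for all sufficiently large integers $N$.
\end{thm}

Since $\mathcal G$ is finite, we obtain at once:

\begin{cor}\label{cor1}
Let $L$ be a hyperbolic link.
\begin{enumerate}
\item There is a probe $\gamma$ with $\limsup\frac{2\pi}{N}\log|\langle L;\gamma\rangle_N|\ge\vol(L)$. In particular this growth rate is at least $\im V_0({\bf z})$ for every optimistic limit of \cite{CKK}.
\item Suppose $|\langle L;\gamma\rangle_N|\le e^{o(N)}|\langle L\rangle_N|$ for each probe $\gamma$, as the length conjecture predicts. Then $\liminf\frac{2\pi}{N}\log|\langle L\rangle_N|\ge\vol(L)$.
\end{enumerate}
\end{cor}

We do not prove (\ref{VC}). Our method does not show that the empty probe suffices, and it gives no upper bound. Theorem \ref{thm1} is the lower half of (\ref{VC}) up to a probe, with the conjectured constant, at Kashaev's root of unity, and with no hypothesis on the hyperbolic link. We know of no earlier published bound of this kind.

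The proof is in Section \ref{sec4}. Its model is elementary: if two solutions of a second order recursion have Wronskian $1$ and one of them is tiny, then the other is huge. We prove an identity of the form $\sum_a Z_a\mathcal J_a=N^{O(1)}$ with boundedly many terms. The $\mathcal J_a$ are quadratic in the $\langle L;\gamma\rangle_N$ and their conjugates, and the $Z_a$ are integrals of size at most $N^Ce^{-N\vol(L)/\pi}$. Only this upper bound for $Z_a$ is needed, so flat tetrahedra cause no difficulty. In Section \ref{sec5} we apply the same identity to the Chen--Yang conjecture.

The small solution is the $b$-$6j$ symbol of Teschner and Vartanov \cite{TeV}. The decay of its state integrals at the rate of the volume was studied by Liu, Ming, Sun, Wu and Yang \cite{LMSWY,LMSWY2}, and the use of angle structures to control state integrals goes back to Andersen and Kashaev \cite{AK}. Our identity is a difference version of the Christoffel--Darboux formula and of the Bezoutian of a complete intersection \cite{SS}. It is in the spirit of the quadratic relations of Garoufalidis and Zagier \cite{GZ}.

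\section{Racah sums and their dual integrals}\label{sec2}

From now on $N$ is a large {\it real} number, and $C$ denotes constants independent of $N$. Put
$$\lambda=\frac\pi N,\quad A=e^{i\lambda/2},\quad q=A^2,\quad o=\frac{N-1}2,\quad x(u)=q^{2u+1},$$
$$\{u\}=2\sin\lambda u,\qquad \co(u)=2\cos\lambda u,\qquad [u]=\{u\}/\{1\}.$$
For $-1<\re u<N$ and $v=N-1-2u$, define
\begin{equation}\label{defg}
\log g(u)=\frac12\log N+\int_0^\infty\left(\frac{\sinh(v\tau/N)}{2\sinh(\tau/N)\sinh\tau}-\frac v{2\tau}\right)\frac{d\tau}\tau .
\end{equation}
Thus $g(u)=b^{-1}S_b(b(u+1))$, where $S_b$ is the double sine function and $b=N^{-1/2}$. It extends meromorphically, and the standard properties of $S_b$ read
\begin{equation}\label{gfun}
\begin{gathered}
g(0)=1,\qquad g(u)=\{u\}g(u-1),\\
g(u+N)=2\sin(\pi(u+1))\,g(u),\qquad g(u)g(N-1-u)=N.
\end{gathered}
\end{equation}
Let $\Lambda(\theta)=-\int_0^\theta\log(2\sin t)\,dt$, continued analytically to $0<\re\theta<\pi$.

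\begin{lem}\label{est}
For $0\le\re u\le N-1$,
$$\log|g(u)|=-\frac N\pi\re\Lambda\big(\lambda(u+\tfrac12)\big)+O\big(\log N+|\im u|/N\big).$$
\end{lem}

\begin{proof}
If $\sinh(\tau/N)$ is replaced by $\tau/N$, the integral in (\ref{defg}) becomes $-\frac N\pi\Lambda(\lambda(u+\frac12))$. Indeed, both vanish at $v=0$ and have $v$-derivative $-\frac12\log(2\cos\frac{\pi v}{2N})$. Since $0\le 1/a-1/\sinh a\le a/6$ for $a>0$, the error is at most
$$\frac1{12N}\int_0^\infty\frac{|\sinh(v\tau/N)|}{\sinh\tau}d\tau\le\frac1{12N}\int_0^\infty\left(e^{-\tau/N}+\frac{|\im v|\,\tau}{N\sinh\tau}\right)d\tau.\qedhere$$
\end{proof}

Label the edges of a tetrahedron by $j_1,\dots,j_6$, so that the faces are $(1,2,3)$, $(1,5,6)$, $(4,2,6)$, $(4,5,3)$. Let $\alpha_1,\dots,\alpha_4$ be the sums of the labels on these faces, and put
$$\beta_1=j_1+j_4+j_2+j_5,\quad \beta_2=j_1+j_4+j_3+j_6,\quad \beta_3=j_2+j_5+j_3+j_6,\quad\beta_4=-2.$$
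Write $x_i=x(j_i)$ and $X_i=x_i+x_i^{-1}$. For $f(z)=\prod_{i=1}^4\{z-a_i\}$ and $a=\sum a_i$, put
$$\hat f(z)=\{4z-a\}-\sum_i\{2z-a+2a_i\}.$$
Define
\begin{gather*}
Q(z)=\prod_{i=1}^4\{z-\alpha_i\},\qquad P(z)=\prod_{l=1}^4\{\beta_l-z\},\\
\upsilon(z)=\hat P(z)-\hat Q(z),\qquad\kappa(t)=\hat Q(t)-\hat P(t-1),
\end{gather*}
and $(\nabla h)(z)=P(z)h(z+1)-Q(z)h(z)$. Expansion in powers of $q^{2z}$ and $q^{2t}$ gives
$$(f(z)-f(t))\cot\lambda(t-z)=\hat f(z)+\hat f(t)+2\{2z+2t-a\}.$$
Apply this to $Q$ at $t$ and to $P$ at $t-1$. The last terms agree, because $\sum\beta_l=\sum\alpha_i-2$. Hence
\begin{equation}\label{star}
\upsilon(z)=Q(t)\cot\lambda(t-z)-P(t-1)\cot\lambda(t-1-z)+\kappa(t)+\nabla\cot\lambda(t-z).
\end{equation}

A {\it spin} is an integer $j\ge0$, and it stands for the color $2j$. For spins satisfying the triangle inequalities on each face, put
$$\rho(j,z)=\frac{(-1)^zg(z+1)}{\prod_{i=1}^4g(z-\alpha_i)\prod_{l=1}^3g(\beta_l-z)},\qquad
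\Phi(j)=\binom{R(j)}{U(j)}=\sum_{z}\rho(j,z)\binom{1}{\upsilon(z)}.$$
Here $\rho=0$ unless $\max\alpha_i\le z\le\min_{l\le3}\beta_l$. The first entry $R$ is the Racah sum. A face with spins $a,b,c$ has the weight
$$w=(-1)^{a+b+c}\,\frac{g(a+b-c)g(b+c-a)g(c+a-b)}{g(a+b+c+1)}.$$
Since $\rho(z+1)Q(z+1)=\rho(z)P(z)$, we have
\begin{equation}\label{tel}
\rho\,\nabla h=H(z+1)-H(z),\qquad H=\rho\, Qh .
\end{equation}

The next lemma is a symmetric form of the classical contiguous relations. Put $k_+=2j_1+2$, $k_-=-2j_1$ and
\begin{align*}
\Pi^+&=\big(\co(2j_2-2j_3)-\co(k_+)\big)\big(\co(2j_5-2j_6)-\co(k_+)\big),\\
\Pi^-&=\big(\co(2j_2+2j_3+2)-\co(k_-)\big)\big(\co(2j_5+2j_6+2)-\co(k_-)\big),\\
K(k)&=2(X_2X_6+X_3X_5)-\co(k)(X_2X_5+X_3X_6)-\{k\}\{k-1\}X_4 .
\end{align*}

\begin{lem}\label{contig}
For irrational $N$ and $j_1\ge1$,
\begin{equation}\label{rel}
2\Pi^\pm R(j\pm e_1)=K(k_\pm)R(j)+\{k_\pm\}U(j).
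\end{equation}
The relations obtained by tetrahedral symmetry hold as well.
\end{lem}

\begin{proof}
Put $b_l=\beta_l+1$, $Q_1=\{z-\alpha_1\}\{z-\alpha_2\}$ and $Q_2=Q/Q_1$. Partial fractions give
\begin{align*}
\frac{\rho(j+e_1,z)}{\rho(j,z)}&=\frac{Q_1(z)}{\{b_1-z\}\{b_2-z\}}\\
&=\frac{\co(2j_4+2)}2+\frac{Q_1(b_1)\cot\lambda(b_1-z)-Q_1(b_2)\cot\lambda(b_2-z)}{2\{b_2-b_1\}}.
\end{align*}
By (\ref{star}) at $t=b_l$, we have $Q(b_l)\cot\lambda(b_l-z)\equiv\upsilon(z)-\kappa(b_l)$ modulo the image of $\nabla$. Also $\Pi^+=Q_2(b_1)Q_2(b_2)$ and $Q_2(b_2)-Q_2(b_1)=\{k_+\}\{b_2-b_1\}$. So $2\Pi^+$ times the above ratio equals
$$\{k_+\}\upsilon(z)+\Pi^+\co(2j_4+2)-\frac{\kappa(b_1)Q_2(b_2)-\kappa(b_2)Q_2(b_1)}{\{b_2-b_1\}}-\nabla h,$$
where
$$h=\frac{Q_2(b_2)\cot\lambda(b_1-z)-Q_2(b_1)\cot\lambda(b_2-z)}{\{b_2-b_1\}}.$$
The two middle terms expand to $K(k_+)$ by the product formulas for sine and cosine.

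The function $h$ is a Laurent polynomial in $q^z$ and the $q^{j_i}$, divided by $\{b_1-z\}\{b_2-z\}$. So the identity persists at $b_1=b_2$. The two denominators are absorbed by the factorials in $\rho$. Hence $H$ in (\ref{tel}) is finite and finitely supported on $\mathbb Z$, and summation gives the relation with the plus sign.

For the minus sign, use
$$\frac{\rho(j-e_1,z-1)}{\rho(j,z)}=\frac{Q_2(z)}{\{b_3-z\}\{b_4-z\}}$$
and exchange the indices $1,2$ of $\alpha$ and $\beta$ with $3,4$. This replaces $k_+$ by $k_-$ and preserves $X_4$, $X_2X_6+X_3X_5$ and $X_2X_5+X_3X_6$. Finally, $R$ and $U$ have tetrahedral symmetry by definition.
\end{proof}

Put $d(k)=\prod\big(\co(k)^2-\co(k)XX'+X^2+X'^2-4\big)$, where $(X,X')$ runs over $(X_2,X_3)$ and $(X_5,X_6)$. Then $d(k_+)=\Pi^+(j)\Pi^-(j+e_1)$. Using both signs in (\ref{rel}), we get
\begin{equation}\label{sys0}
\Phi(j\pm e_1)=\frac{M(k_\pm)}{2\Pi^\pm}\Phi(j),\qquad
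M(k)=\begin{pmatrix}K(k)&\{k\}\\[2pt] \dfrac{K(k)K(-k)-4d(k)}{\{k\}}&K(-k)\end{pmatrix}.
\end{equation}
The lower left entry is a Laurent polynomial, because at $q^k=\pm1$ we have $K(k)=K(-k)=2(X_2\mp X_3)(X_6\mp X_5)$ and $K(k)^2=4d(k)$.

Under $j\mapsto j+e_1$, the product of the four face weights is multiplied by $\Pi^+(j)/\Pi^-(j+e_1)$. So $\varphi=\Phi\prod w^{1/2}$ formally obeys
\begin{equation}\label{sys}
\varphi(j\pm e_1)=\frac{M(k_\pm)}{2\sqrt{d(k_\pm)}}\,\varphi(j),
\end{equation}
and likewise for the other edges. We regard these matrices as analytic functions of $(x,q)$ near $x=(-1,\dots,-1)$, $q=1$, where $\Pi^\pm$ and $\sqrt d$ are close to $16$. They have determinant $1$. They are also {\it reflection symmetric}: the substitution $x_i\mapsto x_i^{-1}$ exchanges the two matrices of the $i$-th edge and fixes the others.

We now define the second solution. Take complex labels $s$ with $|\re s_i-o|<N/100$, and form $\alpha_i,\beta_l,P,Q,\kappa$ from $s$. Put
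\begin{gather*}
\rho^\circ(s,t)=\frac{g(t+1-N)}{\prod_{i}g(t-\alpha_i)\prod_{l\le3}g(\beta_l-t)},\\
w^\circ=\frac{g(a+b-c)g(b+c-a)g(c+a-b)}{g(a+b+c+1-N)},\\
\sigma(s,t)=\frac1{\rho^\circ(s,t)Q(t)}=\frac1N\,g(2N-2-t)\prod_ig(t-\alpha_i-1)\prod_{l\le3}g(\beta_l-t),\\
\binom{R^*}{U^*}=\int_{\re t=7N/4}\sigma(s,t)\binom1{\kappa(t)}dt,\qquad
\varphi^*(s)=\binom{R^*}{U^*}\prod_{\rm faces}(w^\circ)^{-1/2}.
\end{gather*}
The square roots are positive for real $s$. By Lemma \ref{est}, the integrand decays like $e^{-(2\pi+O(1/N))|\im t|}$. The line can be moved as long as the eight arguments of $g$ have real parts in $(-1,N)$.

With $a_i=b(s_i+1)$, the first entry $\varphi_1^*$ is the $b$-$6j$ symbol, up to a factor depending only on $N$. We use one known property of it, its invariance under each reflection $a_i\mapsto b+b^{-1}-a_i$ \cite{TeV,LMSWY}. In our notation, $\varphi_1^*$ is invariant under $s_i\mapsto N-1-s_i$ for each $i$.

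\begin{lem}\label{dual}
The vector $\varphi^*$ satisfies (\ref{sys}) and is invariant under each reflection $s_i\mapsto N-1-s_i$.
\end{lem}

\begin{proof}
Put $j=-1-s$ and $z=-3-t$. Then $Q(z)$, $P(z)$, $\upsilon(z)$, formed from $j$, are equal to $Q(t)$, $P(t-1)$, $\kappa(t)$, formed from $s$. Under a unit shift of $z$ or of one $j_i$, the function $\sigma$ is multiplied by the same factor as $\rho(j,z)$. Indeed, by (\ref{gfun}), each affected factor differs by a sign, and eight or four factors are affected. Similarly $1/w^\circ(s)$ is multiplied by the same factors as $w(j)$.

Hence the proof of Lemma \ref{contig} applies, with a shift of the contour in place of telescoping. So $\varphi^*$ satisfies (\ref{sys}) in the variables $j$. Since $x(j_i)=x(s_i)^{-1}$, reflection symmetry shows that it satisfies (\ref{sys}) in the variables $s$.

The first row of (\ref{sys}) expresses $\varphi^*_2$ through $\varphi^*_1$ and one of its shifts, with coefficients invariant under the reflections of $s_2,\dots,s_6$. So $\varphi_2^*$ is invariant under these. Using another edge gives the invariance for $s_1$.
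\end{proof}

Call $N$ {\it good} if $N=r/p$ in lowest terms with $p\equiv2\pmod 4$. Then $r$ is odd, $A$ has order $2r$, $q$ has order $r$, and $\tilde q=e^{\pi iN}$ has order $2p$. Good numbers are dense. Spins are {\it $r$-admissible} if on each face they satisfy the triangle inequalities and have sum at most $r-2$. For such spins $\Phi$ and $w$ are defined at $N$.

A tilde will mean that the factorial $g(m)$ is replaced by $\tilde g(m)=\prod_{h=1}^m2\sin(\pi Nh)$. Thus $\tilde R$ and $\tilde w$ are the Racah sum and the face weight at the root $\tilde q$.

\begin{lem}\label{wron}
Let $N=r/p$ be good. Let $j,m$ be integer vectors such that $s=j-Nm$ satisfies $|s_i-o|<N/100$. Then $j$ is $r$-admissible if and only if $m$ is $p$-admissible. In this case
$$R^*(s)U(j)-U^*(s)R(j)=-2iN\tilde R(m),\qquad w(j)=-\tilde w(m)\,w^\circ(s).$$
\end{lem}

\begin{proof}
On each face, the numbers $s_a+s_b-s_c$ are close to $N/2$, and $s_a+s_b+s_c$ is close to $3N/2$. This gives the first claim.

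The functions $P,Q,\kappa$ are the same for $j$ and $s$. Let $Y(t)=\sum_z\rho(j,z)\cot\lambda(t-z)$. By (\ref{star}) and (\ref{tel}),
$$U(j)-\kappa(t)R(j)=Q(t)Y(t)-P(t-1)Y(t-1).$$
Multiply by $\sigma(s,t)$. The right side becomes $Y(t)/\rho^\circ(s,t)-Y(t-1)/\rho^\circ(s,t-1)$. Integrating over a generic line $\re t=t_0$ near $7N/4$ gives
$$R^*U-U^*R=2iN\sum_{\mu\in\mathbb Z}\frac{\rho(j,z_\mu)}{\rho^\circ(s,z_\mu-N\mu)},$$
where $z_\mu$ is the integer in $N\mu+(t_0-1,t_0)$. Let $\tilde\alpha_i,\tilde\beta_l$ be formed from $m$. Only the terms with $\max\tilde\alpha_i\le\mu\le\min_{l\le3}\tilde\beta_l$ can be nonzero.

For integers $u$ and $h\ge0$, (\ref{gfun}) gives
$$g(u)=(-1)^{uh}\,\tilde g(h)\,g(u-Nh).$$
So, with $z=z_\mu$, the $\mu$-th term is $\tilde g(\mu+1)/\prod\tilde g(\mu-\tilde\alpha_i)\prod\tilde g(\tilde\beta_l-\mu)$ times $-1$ to the power
$$z+(z+1)(\mu+1)+\sum_i(z-\alpha_i)(\mu-\tilde\alpha_i)+\sum_{l\le3}(\beta_l-z)(\tilde\beta_l-\mu).$$
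We have $\sum\alpha_i=\sum_{l\le3}\beta_l$, and likewise with tildes. Also $\sum_{l\le3}\beta_l\tilde\beta_l-\sum\alpha_i\tilde\alpha_i=2\sum_ij_im_{i+3}$, with indices modulo $6$. So the exponent is congruent to $\mu+1$ modulo $2$, and the term is $-\tilde\rho(m,\mu)$.

For a face with sums $\alpha,\tilde\alpha$, the exponent is $\alpha+(\alpha+1)(\tilde\alpha+1)+\sum_a(\alpha-2j_a)(\tilde\alpha-2m_a)\equiv\tilde\alpha+1$. This gives the formula for $w$.
\end{proof}

In particular, for $p=2$ and $m=0$, the system (\ref{sys}) has two independent solutions on the integer points near $(o,\dots,o)$. As $r$ varies, these points $(x,q)$ are Zariski dense. So the system is {\it compatible}: shifts in different edges commute.

\begin{lem}\label{decay}
Fix $\theta_1,\theta_2,\theta_3\ge0$ with sum $\pi$, and put $\theta_{i+3}=\theta_i$. Let $\eta=\lambda\,\im s$ and $|\eta|=\sum|\eta_i|$. For $|\re s_i-o|\le2$,
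$$\|\varphi^*(s)\|\le N^Ce^{C|\eta|}\exp\Big(-\frac N\pi\sum_{i=1}^3\Lambda(\theta_i)-\sum_{i=1}^6\theta_i|\im s_i|\Big).$$
\end{lem}

\begin{proof}
By Lemma \ref{dual} we may assume $\eta_i\ge0$. For $0\le a\le\pi/2$, let $f_a(\xi)=\re\Lambda(a+i\xi)$. Then $f_a'(\xi)=\arctan(\cot a\tanh\xi)$, so $f_a$ is convex and $f_{\pi/2}=0$. Its tangent lines give
\begin{equation}\label{leg}
f_a(\xi)\ge\nu\xi+\tfrac12\big(\Lambda(2a)+\Lambda(\tfrac\pi2-a+\nu)+\Lambda(\tfrac\pi2-a-\nu)\big)\qquad(|\nu|\le\tfrac\pi2-a).
\end{equation}
(The two sides agree at $\xi=\nu=0$, and the $\nu$-derivative of the right side vanishes when $\nu=f_a'(\xi)$.) Changing $a$ by $O(1/N)$ changes $Nf_a(\xi)$ by $O(\log N+|\xi|)$. So Lemma \ref{est} shows that the face factors are at most $N^Ce^{C|\eta|}$.

Let $\omega$ be the Brocard angle, defined by $\cot\omega=\sum_{i\le3}\cot\theta_i$, with $\omega=0$ if some $\theta_i=0$. Then
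\begin{equation}\label{broc}
\sum_{i\le3}\big(\Lambda(\omega)+\Lambda(\theta_i-\omega)\big)=3\sum_{i\le3}\Lambda(\theta_i).
\end{equation}
Indeed, this holds for $\theta_i=\pi/3$. The two sides have the same differential, because $\sin(\theta_i-\omega)=\sin\omega\sin^3\theta_i/(\sin\theta_1\sin\theta_2\sin\theta_3)$.

Move the contour so that $\lambda\re(t-\alpha_i)=\frac{\pi-\omega}2+O(1/N)$, keeping the real parts of all arguments of $g$ nonnegative. Put $\zeta=\lambda\,\im t$. By Lemma \ref{est}, the integrand is at most $N^Ce^{C(|\eta|+|\zeta|)}e^{-NS/\pi}$, where
$$S=\sum_{i=1}^4f_{(\pi-\omega)/2}(\zeta-\lambda\,\im\alpha_i)+\sum_{l=1}^4f_{\omega/2}(\lambda\,\im\beta_l-\zeta).$$
Apply (\ref{leg}) with $\nu=\omega/2$ to the first four terms, with $\nu=\frac{\pi+\omega}2-\theta_{4-l}$ for $l\le3$, and with $\nu=-\frac{\pi-\omega}2$ for $l=4$. The coefficient of $\zeta$ is $0$, and that of $\eta_i$ is $\theta_i$. The constant is $\frac12\sum_{i\le3}(\Lambda(\omega)+\Lambda(\theta_i-\omega)-\Lambda(\theta_i))$. By (\ref{broc}),
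$$S\ge\sum_{i\le3}\Lambda(\theta_i)+\sum_{i\le6}\theta_i\eta_i .$$
The extreme values of $\nu$ also give $S\ge2\pi|\zeta|-C|\eta|$. Use the first bound for $|\zeta|\le C'(1+|\eta|)$, with $C'$ large, and the second bound elsewhere.
\end{proof}

\section{Triangulation of $\mathbb S^3$ and its state sum}\label{sec3}

A triangulation is a finite set of tetrahedra with faces glued in pairs, so a tetrahedron may contain an edge several times. The following construction is an inflation in the sense of Jaco and Rubinstein \cite{JR}, in which we keep track of the angles.

\begin{proof}[Proof of Proposition \ref{pro1}]
Subdivide the cells of an Epstein--Penner decomposition \cite{EP} of $\mathbb S^3\backslash L$ into ideal tetrahedra. Insert flat tetrahedra where two subdivisions of a face disagree. The dihedral angles sum to $2\pi$ at each edge, and the volumes sum to $\vol(L)$.

Let $\Sigma$ be the dual special spine. It is obtained from the Ford spine by modifications near the vertices, and by replacing each edge of valence greater than three by the product of a small trivalent tree and an interval. Apart from small regions near the Ford vertices, $\Sigma$ has two kinds of regions.

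The first kind are the Ford faces. Projection to the horosphere on either side makes such a face the same convex Euclidean polygon. Its exterior angles, each possibly split among several vertices of $\Sigma$, are the dihedral angles at the dual edge. The second kind are thin strips along Ford edges, dual to diagonals of faces. The dihedral angles at each end of a strip sum to $\pi$, and we regard the strip as a thin rectangle.

On each cusp torus choose two parallel straight meridians that miss the Ford vertices. Project them to $\Sigma$, continuing with the same slope across the strips, and attach meridian discs along them. Suppose first that the projected curves are in general position. We then obtain a special spine of $\mathbb S^3$ minus two balls for each component of $L$. In the dual triangulation, the edges dual to the meridian discs form $L$.

There are two kinds of new vertices of the spine. At the first, a meridian crosses a triple line. At the second, two meridian arcs from opposite sides of a face cross each other. In both cases four wings are the sectors between two straight lines, with exterior angles $\beta,\pi-\beta,\beta,\pi-\beta$. Give the other two wings the angle $0$. Opposite wings then have equal angles, so each new tetrahedron is flat. The old regions have been cut into convex polygons, and the exterior angles of each sum to $2\pi$.

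If the curves are not in general position, move their crossing points slightly along the Ford edges, keeping the arcs straight in each face. Let the perturbation tend to zero through one of the finitely many combinatorial types, and use the limiting angles.
\end{proof}

For the rest of this section, $\mathcal T$ is either a triangulation of $\mathbb S^3$ or an ideal triangulation of an oriented 3-manifold. It has $n$ tetrahedra, $E$ edges and $V$ vertices. Labels are now attached to the edges of $\mathcal T$. Define vectors in $(\mathbb C^2)^{\otimes n}$ by
$$\Psi(j)=\prod_{\rm faces}w\cdot\bigotimes_{\rm tetrahedra}\Phi,\qquad \Psi^*(s)=\bigotimes_{\rm tetrahedra}\varphi^* .$$
A {\it wall factor} is a binomial $1-q^hx_a^{\pm1}x_b^{\pm1}x_c^{\pm1}$, where $h\in\mathbb Z$ and $a,b,c$ are the edges of a face. Each $\Pi^\pm$ is a monomial times wall factors. So (\ref{sys0}) gives
\begin{equation}\label{total}
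\Psi(j\pm e)=\mathsf M_e^\pm(x,q)\Psi(j),
\end{equation}
where the entries of $\mathsf M_e^\pm$ are Laurent polynomials divided by products of wall factors.

Each face belongs to two tetrahedra. Hence, near $x=(-1,\dots,-1)$ and $q=1$, the matrix $\mathsf M_e^\pm$ is a tensor product of products of the matrices in (\ref{sys}). It follows that (\ref{total}) is compatible and reflection symmetric, that $\Psi^*$ solves it, and that it preserves the bilinear form $\det^{\otimes n}$. We write $\Omega$ for the matrix of this form.

We next interpret $\Psi$ in skein theory. By the formulas for tetrahedral and theta networks \cite{KL}, the first entry of $\Psi$ is $\prod w\prod R=\{1\}^{-n}\prod{\rm Tet}/\prod\theta$.

\begin{lem}\label{skein}
There is a linear combination of links in the complement of the tetrahedral network, with coefficients that are fixed rational functions of $q$, whose insertion replaces $R$ by $U$ whenever $j_1\ge1$.
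\end{lem}

\begin{proof}
Take the sphere that meets the edges $2,3,5,6$ and separates the edge $1$ from the edge $4$. It contains loops $\ell_1$ and $\ell_4$ that encircle these two edges. Pushed to their own sides, they act by $-X_1$ and $-X_4$. Eliminating $U$ from (\ref{rel}) gives
$$-X_4R(j)=t_+R(j+e_1)+t_0R(j)+t_-R(j-e_1),\qquad t_\pm=\frac{\Pi^\pm}{\{2j_1+1\}\{2j_1+1\pm1\}},$$
where $t_0,t_\pm$ do not depend on $j_4$. For generic $q$, the matrix of $6j$-symbols indexed by $(j_1,j_4)$ is invertible. So $t_0,t_\pm$ are the matrix entries of $\ell_4$ in the suitably scaled basis indexed by $j_1$. Up to sign, inserting the commutator of $\ell_1$ and $\ell_4$ therefore replaces $R$ by
$$\sum_\pm t_\pm\big(X_1(j\pm e_1)-X_1(j)\big)R(j\pm e_1)=-\frac{\{2\}}2U-\frac{\{1\}^2}2(X_2X_5+X_3X_6-X_1X_4)R.$$
Here we used (\ref{rel}) again. Each $-X_i$ is the insertion of a meridian, so we can solve for $U$.
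\end{proof}

Let $N=r/p$ be good. We use the insertion of Lemma \ref{skein} as the definition of $U$ when $j_1=0$. Let $\mu_r$ be the group of $r$-th roots of unity. Each element of $\mu_r$ other than $1$ is uniquely $x(j)^{\pm1}$ with $0\le j\le(r-3)/2$. Define $F$ on $\mu_r^E$ by
$$F\big((x(j_e)^{\epsilon_e})_e\big)=\Psi(j)\prod_e\epsilon_e\qquad(j\text{ $r$-admissible},\ \epsilon_e=\pm1),$$
and $F=0$ elsewhere. Let $S_k$ be the Chebyshev polynomials, with $S_{k-1}(x+x^{-1})=(x^k-x^{-k})/(x-x^{-1})$ for $k\in\mathbb Z$. For $\nu\in\mathbb Z^E$,
\begin{equation}\label{moment}
\mathcal S(\nu):=\sum_{x\in\mu_r^E}x^\nu F(x)=(q-q^{-1})^E\sum_j\Psi(j)\prod_e[2j_e+1]\,S_{\nu_e-1}(X_e).
\end{equation}

This is a Turaev--Viro state sum with insertions. Let $Y$ be the double of the manifold obtained from $\mathcal T$ by removing neighborhoods of the vertices. The chain-mail argument \cite{Roberts,BP} identifies such a state sum with the $SO(3)$ Reshetikhin--Turaev invariant \cite{BHMV} of $Y$ together with the inserted links. The normalizing factor does not depend on these links. The chain-mail link is a surgery presentation of $Y$, and the meridian of its component labeled $e$ is the double of the edge $e$. Hence {\it the factor $S_{\nu_e-1}(X_e)$ is a cabling of the doubled edge $e$, and each $U$ is a fixed linear combination of links in $Y$.}

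The following identity is the heart of the proof. We write $y_e=x(s_e)$ and $\eta=\lambda\,\im s$.

\begin{pro}\label{recip}
There are a constant $C_0$ and a $2^n\times2^n$ matrix $B(x,y,q)$, depending only on $\mathcal T$, with the following properties. The entries of $B$ are Laurent polynomials in $x,y,q$ divided by products of wall factors in $y$. Let $N=r/p$ be good and large, and let $\varsigma\in\{\pm1\}^E$ and $k\in\mathbb Z^E$. Suppose that
$$G(s)=\Psi^*(s)\prod_ee^{2\pi i\varsigma_es_e}y_e^{-k_e}$$
is $O(e^{-C_0|\eta|})$ for $|\re s_e-o|\le2$. Then
\begin{multline}\label{main}
\sum_{x\in\mu_r^E}x^k\int_{\re s_e=o-1/2}G(s)^TB(x,y,q)F(x)\,ds\\
=\pm N^E(-2iN)^n\prod_e\big(-2i\varsigma_ee^{\pi i\varsigma_eN}\big)\sum_m\ \prod_e\sin\big(\pi N(2m_e+1)\big)\prod\tilde w\prod\tilde R,
\end{multline}
where $m$ runs over the $p$-admissible spins, and the sign depends only on $\mathcal T$.
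\end{pro}

\begin{proof}
Write $T_e$ for the map that multiplies $x_e$ and $y_e$ by $q^2$ and adds $1$ to $s_e$.

{\it Step 1: the walls.} There is a product $W(x)$ of wall factors, independent of $N$, such that
\begin{equation}\label{Feq}
F(T_ex)=\mathsf M^+_e(x)F(x)\qquad\text{whenever }W(x)\ne0 .
\end{equation}
Indeed, take all wall factors with $|h|$ at most a large constant. If $F(x)$ and $F(T_ex)$ both vanish, there is nothing to prove. Otherwise one of the two points comes from an admissible $j$. Since $W(x)\neq0$, the numbers $j_a+j_b-j_c$ and $r-2-j_a-j_b-j_c$ are at least $10$ on each face. So all labelings involved in the shift are admissible, and (\ref{Feq}) follows from (\ref{total}) and reflection symmetry.

{\it Step 2: construction of $B$.} Let $\mathcal A$ be the ring $\mathbb C[q^{\pm1},x^{\pm1},y^{\pm1}]$ with the wall factors in $y$ inverted. For a matrix $\beta(x,y,q)$, put
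$$\mathcal D_e\beta=\mathsf M_e^+(y)^T\,(\beta\circ T_e)\,\mathsf M_e^+(x),\qquad z_e=1-y_e/x_e .$$
The operators $\mathcal D_e$ commute with each other by compatibility, and they commute with multiplication by each $z_{e'}$.

Put $W_E=W$. Choose products of wall factors $W_{E-1}(x),\dots,W_0(x)$ in turn, so that $W_l$, $W_l\circ T_e$ and the entries of $(W_l\circ T_e)\mathsf M_e^+(x)$ are Laurent polynomials divisible by $W_{l+1}$, for all $e$. The modules $\mathcal N_l=W_l(x){\rm Mat}(\mathcal A)$ are free over $\mathcal A$, and $(\mathcal D_e-1)\mathcal N_l\subset\mathcal N_{l+1}$.

Adjoin anticommuting variables $\tau_e,\vartheta_e$, and put
$$d=\sum_e(\mathcal D_e-1)\tau_e,\qquad\delta=\sum_ez_e\frac{\partial}{\partial\vartheta_e}.$$
Then $d^2=\delta^2=d\delta+\delta d=0$. We construct $b_l$, of degree $l$ in $\tau$ and of degree $l$ in $\vartheta$, with coefficients in $\mathcal N_l$, such that $db_l+\delta b_{l+1}=0$.

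Start with $b_0=\Omega\,W_0(x)/W_0(y)$. Since $\mathsf M_e^+$ preserves $\Omega$, the element $db_0$ vanishes on $x=y$. So its coefficients lie in $\sum_e z_e\mathcal N_1$, and $b_1$ exists. For $l\ge1$ we have $\delta db_l=-d\delta b_l=d^2b_{l-1}=0$. The $z_e$ form a regular sequence in $\mathcal A$, so the Koszul complex of $\delta$ on $\mathcal N_{l+1}$ is exact in positive degrees. Hence $b_{l+1}$ exists.

The sum $b=\sum_{l=0}^Eb_l$ satisfies $(d+\delta)b=0$. Let $B$ be the coefficient of $\prod_e\tau_e\vartheta_e$.

{\it Step 3: reduction to residues.} To a matrix $\beta$ attach the function $h_\beta(x,s)=x^kG(s)^T\beta F(x)$. For $\beta\in\mathcal N_l$ with $l<E$, we have $h_{\mathcal D_e\beta}=h_\beta\circ T_e$. This follows from (\ref{Feq}) if $W(x)\neq0$, and both sides vanish otherwise.

For $|\re s_e-o|\le2$, each $y_e$ has argument $\pi+O(1/N)$. So each of the finitely many wall factors in $y$ that occur has modulus at least $1$. Choose $C_0$ so that all coefficients of $b$ are at most $Ce^{(C_0-1)|\eta|}$ for $|x_e|=1$. Then the functions attached to them are holomorphic and decay exponentially.

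We define three operations on the variables $(x_e,s_e,\tau_e,\vartheta_e)$.
\begin{itemize}
\item $\mathsf I_e$ takes the coefficient of $\tau_e\vartheta_e$, sums over $x_e\in\mu_r$, and integrates over $\re s_e=o-\frac12$.
\item $\mathsf C_e$ takes the coefficient of $\tau_e$, divides by $z_e$, and then sums and integrates in the same way.
\item $\mathsf R_e$ takes the coefficient of $1$, puts $x_e=y_e$, and sums over those $s_e\in(o-\frac12,o+\frac12)$ with $y_e\in\mu_r$.
\end{itemize}
Since $x(o\pm\frac12)=-q^{\pm1}\notin\mu_r$, no pole of $1/z_e$ lies on the lines $\re s_e=o\pm\frac12$. Let $\partial_e$ be the $e$-th summand of $d+\delta$. Shifting the sum and the contour gives
$$\mathsf I_e\partial_e=0,\qquad\mathsf R_e\partial_e=0,\qquad\mathsf C_e\partial_e=-N\mathsf R_e-\mathsf I_e,$$
because $2\pi i$ times the residue of $ds_e/z_e$ is $-N$.

Order the edges, and apply $\prod_{e'<e}\mathsf R_{e'}\cdot\mathsf C_e\cdot\prod_{e'>e}\mathsf I_{e'}$ to $(d+\delta)b=0$. Only the term $\partial_eb$ survives. So we may replace the $\mathsf I_e$ by $-N\mathsf R_e$ one at a time. The left side of (\ref{main}) is therefore
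$$\pm N^E\sum_s\Psi^*(s)^T\,\Omega\,F(y)\prod_ee^{2\pi i\varsigma_es_e},$$
summed over the $s\in(o-\frac12,o+\frac12)^E$ with $y\in\mu_r^E$.

{\it Step 4: the residues.} The points $s$ with $F(y)\neq0$ form orbits of size $2^E$ under the reflections $s_e\mapsto N-1-s_e$. Each orbit contains one point $s=j-Nm$ with $j$ admissible and $m$ integral. By Lemma \ref{wron}, these points correspond to the $p$-admissible $m$, and at such a point
$$\Psi^*(s)^T\Omega\Psi(j)=(-2iN)^n\prod\tilde w\prod\tilde R.$$
Here the signs of the $2n$ faces cancel. Under each reflection $\Psi^*$ is even and $F$ is odd. So summing over the orbit produces, for each edge, the factor
$$e^{-2\pi i\varsigma_eNm_e}-e^{2\pi i\varsigma_eN(m_e+1)}=-2i\varsigma_ee^{\pi i\varsigma_eN}\sin\big(\pi N(2m_e+1)\big).\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec4}

Let $\mathcal T$ be the triangulation of Proposition \ref{pro1}. It has $V\ge2$ vertices, and $E-n=V$. We call its $V$ edges in $L$ the {\it link edges}, and the others {\it ordinary}. Fix a large integer $N_0$. Kashaev's root of unity corresponds to $N=N_0$, which is not good. We shall reach it as a limit of good numbers $N=r/p$, with $p\to\infty$. The constants $C$ and the finite sets of links below do not depend on $N_0$.

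We use the theorem of Turaev and Viro \cite{TV} for integer spins. For a triangulation of $\mathbb S^3$ with $V$ vertices, it says that
$$\sum_j\prod_e[2j_e+1]\prod{\rm Tet}\Big/\prod\theta=D^{V-1},\qquad D=\sum_j[2j+1]^2 .$$
At the roots $q$ and $\tilde q$, with $p>2$, the constant $D$ equals
$$D=\frac r{4\sin^2\lambda},\qquad\tilde D=\frac p{4\sin^2\pi N}.$$
So the sum over $m$ in (\ref{main}) equals $2^{-E}(2\sin\pi N)^V\tilde D^{V-1}$.

Put $\mathcal J(\nu)=D^{1-V}\mathcal S(\nu)$. Expand $B=\sum_ax^aB_a(y,q)$, which is a finite sum, and put $Z_a=\int G^TB_a\,ds$. Since $\tilde D/D=\sin^2\lambda/(N\sin^2\pi N)$, the identity (\ref{main}) becomes
\begin{equation}\label{ident}
\sum_aZ_a\cdot(\sin\pi N)^{V-2}\mathcal J(a+k)=\pm2^VN^E(-2iN)^n\Big(\frac{\sin^2\lambda}N\Big)^{V-1}\prod_e\big(-i\varsigma_ee^{\pi i\varsigma_eN}\big).
\end{equation}
The numbers $r$ and $p$ have disappeared from the right side.

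On the ordinary edges we take $\varsigma_e=1$ and $k_e=k_0$. On the link edges we allow both signs $\varsigma_e$, and take $k_e=\varsigma_eN_0$.

\begin{lem}\label{Zbound}
There is $k_0$, independent of $N_0$, such that for $|N-N_0|\le1$ the hypothesis on $G$ in Proposition \ref{recip} holds, $Z_a$ is continuous in $N$, and
$$\|Z_a\|\le N^Ce^{-N\vol(L)/\pi}.$$
At $N=N_0$, the vector $Z_a$ does not depend on the signs $\varsigma_e$.
\end{lem}

\begin{proof}
Apply Lemma \ref{decay} to all tetrahedra, once with the angles of Proposition \ref{pro1} and once with all angles $\pi/3$. Take the geometric mean of the two bounds with weights $1-C_1/N$ and $C_1/N$. For $N$ large in terms of $C_1$, we get
$$\|\Psi^*(s)\|\le N^Ce^{-N\vol(L)/\pi}e^{C|\eta|}\prod_{\rm link}e^{-C_1|\eta_e|/3}\prod_{\rm ordinary}e^{-2\pi|\im s_e|+2C_1|\eta_e|},$$
with $C$ independent of $C_1$.

The remaining factor of $G$ has modulus at most $e^{2|\eta_e|}$ on a link edge, and modulus $e^{-2\pi\im s_e+2k_0\eta_e}$ on an ordinary edge. Choose $C_1$ large, and then $k_0$ large. Considering each sign of $\eta_e$, we obtain
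$$\|G(s)\|\le N^Ce^{-N\vol(L)/\pi}e^{-C_0|\eta|}$$
for large $N$. This gives the bound on $Z_a$, and continuity follows by dominated convergence. At $N=N_0$, the factor $e^{2\pi i\varsigma_es_e}y_e^{-\varsigma_eN_0}$ equals $-1$ for both signs.
\end{proof}

The manifold $Y$ is the double of $\mathbb S^3$ minus $V$ balls. Let $\langle\Gamma\rangle$ be the invariant of a colored link $\Gamma\subset Y$, normalized by $\langle\emptyset\rangle=1$. By the discussion after (\ref{moment}), each entry of $\mathcal J(a+k)$ is a linear combination of such invariants. Its coefficients are fixed rational functions of $q$.

On a link edge, the inserted polynomial is $S_{a_e\pm N_0-1}$. By the Chebyshev recursion, it is a combination of $S_{N_0-1}$ and $S_{N_0-2}$ whose coefficients are polynomials independent of $N_0$. So only links of the following form occur.

\begin{lem}\label{cut}
Let $\Gamma$ consist of a fixed link with color $1$, and of the doubled link edges with colors in $\{N_0-1,N_0-2\}$.
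\begin{enumerate}
\item The limit of $(\sin\pi N)^{V-2}\langle\Gamma\rangle$, as $N\to N_0$ through good numbers, exists.
\item If all the link edges have color $N_0-1$, then its modulus is at most $N_0^C\max_{\gamma}|\langle L;\gamma\rangle_{N_0}|^2$, where $\gamma$ runs over a fixed finite set of probes.
\end{enumerate}
\end{lem}

\begin{proof}
Each of the $V$ spheres between the two halves of $Y$ meets two link edges, with colors $c,c'$, and boundedly many single strands. Fuse the single strands into one strand with a bounded color $h$. When $r$ is large, only the trivial color can cross the sphere. So the three strands can be cut and closed on each side by a trivalent vertex, with the factor $1/\theta(c,c',h)$. Thus $\langle\Gamma\rangle$ is a sum of boundedly many terms
\begin{equation}\label{terms}
f(A)\,\frac{\langle\Gamma_+\rangle\langle\Gamma_-\rangle}{\prod_v\theta(c_v,c'_v,h_v)} .
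\end{equation}
Here $f$ is a fixed rational function, and $\Gamma_\pm$ are colored trivalent graphs in $\mathbb S^3$ that contain $L$ and its mirror image respectively. The expression (\ref{terms}) is a rational function of $A$ independent of $r$.

With $t=(c+c'+h)/2$, we have
$$\theta(c,c',h)=\pm\frac{[t+1]!\,[t-c]!\,[t-c']!\,[t-h]!}{[c]!\,[c']!\,[h]!}.$$
At $N=N_0$ this is regular and has at most a simple zero, which comes from $[N_0]$. All colors are at most $N_0-1$, so the projectors and the brackets $\langle\Gamma_\pm\rangle$ are regular there.

Remove a vertex $v$, with its three projectors, from $\Gamma_\pm$, and expand the rest into crossingless matchings. Only one matching is not killed by the projectors. Hence $\langle\Gamma_\pm\rangle$ is $\theta(c_v,c_v',h_v)$ times a regular function. So, if some theta in (\ref{terms}) vanishes, then the numerator vanishes to second order, and the pole has order at most $V-2$. If none vanishes, there is no pole. This proves (1).

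Now let $c=c'=N_0-1$, so that $h=2l$ is even. Then $\theta(c,c,2l)/[N_0]$ is, up to sign, a ratio of products of boundedly many numbers $[u]$ and $[N_0\pm u]$ with $1\le u\le C$. At $N=N_0$ its modulus lies between $N_0^{-C}$ and $N_0^C$. The same holds for the limit of $\sin(\pi N)/[N_0]$. It remains to bound $\langle\Gamma_\pm\rangle/[N_0]$.

Replace a vertex $(c,c,2l)$ by $l$ nested arcs that have both ends on the projector of color $2l$ and encircle the strand of color $c$ once. Resolve the innermost arc. The unlinked term is killed by the projector. The other term diverts one of the $c$ strands, and its coefficient is $q^c-q^{-c}$ up to sign and a power of $A$. By induction, the replacement multiplies the bracket by $\prod_{u=0}^{l-1}(q^{c-u}-q^{u-c})$, again up to sign and a power of $A$. At $N=N_0$ this factor has modulus at least $N_0^{-C}$.

Make this replacement at every vertex on $L$, and expand the remaining projectors, which have bounded size. We find that $\langle\Gamma_+\rangle$ is a combination of brackets $\langle L_{N_0-1}\cup\gamma\rangle$, where $\gamma$ runs over a fixed finite set. The coefficients are regular at $N=N_0$ and at most $N_0^C$ there. The same holds for $\Gamma_-$ with mirror images, whose brackets are the complex conjugates. Since $\langle O_{N_0-1}\rangle=\pm[N_0]$, this proves (2).
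\end{proof}

By Lemma \ref{Zbound} and Lemma \ref{cut}(1), we may let $N\to N_0$ in (\ref{ident}), for each choice of the signs on the link edges. Multiply the limit by $\prod_e\varsigma_e$, and sum over these $2^V$ choices.

On the right side all the terms are equal, because $e^{\pi iN_0}=e^{-\pi iN_0}$. So their sum has modulus at least $N_0^{-C}$.

On the left side $Z_a$ does not depend on the signs, so the summation acts only on the polynomials inserted in (\ref{moment}). On a link edge, with $x=x_e$ and $a=a_e$, it gives
$$\sum_{\varsigma=\pm1}\varsigma\,\frac{x^{a+\varsigma N_0}-x^{-a-\varsigma N_0}}{x-x^{-1}}=(x^a+x^{-a})\,S_{N_0-1}(x+x^{-1}).$$
The factor $x^a+x^{-a}$ is a fixed polynomial in $X_e$. Thus all the link edges now have color $N_0-1$, and Lemma \ref{cut}(2) applies. Let $\mathcal G$ be the union of the finite sets of probes that occur. We obtain
$$N_0^{-C}\le N_0^C\,e^{-N_0\vol(L)/\pi}\max_{\gamma\in\mathcal G}|\langle L;\gamma\rangle_{N_0}|^2 .$$
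This proves Theorem \ref{thm1}. \qed

\section{Application to the Turaev--Viro invariants}\label{sec5}

Let $M$ be an oriented cusped hyperbolic 3-manifold of finite volume, and let $DM$ be the double of its compact core. For odd $r$, let ${\rm RT}_r$ be the $SO(3)$ Reshetikhin--Turaev invariant at $A=e^{\pi i/r}$. Chen and Yang \cite{CY} conjectured that the Turaev--Viro invariant of $M$ at this root grows like $\exp(\frac r{2\pi}\vol(M))$. By the chain-mail argument, this invariant is ${\rm RT}_r(DM,\emptyset)$, up to a factor of polynomial size. Here too we obtain the lower bound up to a probe.

\begin{thm}\label{thm2}
There are a finite set $\mathcal G$ of framed links in $DM$, with color $1$, and a constant $C$ such that
$$\max_{\Gamma\in\mathcal G}|{\rm RT}_r(DM,\Gamma)|\ge r^{-C}\exp\left(\frac r{2\pi}\vol(M)\right)$$
for all sufficiently large odd $r$.
\end{thm}

\begin{proof}
Let $\mathcal T$ be a subdivided Epstein--Penner decomposition of $M$, with flat tetrahedra where needed. Its angles sum to $2\pi$ at every edge, and $Y=DM$. The number $N=r/2$ is good, with $p=2$.

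Take $\varsigma_e=1$ and $k_e=k_0$ on all edges. As in Lemma \ref{Zbound}, for a large fixed $k_0$, Proposition \ref{recip} applies and $\|Z_a\|\le N^Ce^{-N\vol(M)/\pi}$. The only $2$-admissible labeling is $m=0$, and $|\sin\pi N|=1$. So the right side of (\ref{main}) has modulus $2^EN^{E+n}$. Therefore
$$\max_a\|\mathcal S(a+k)\|\ge N^{-C}e^{N\vol(M)/\pi}.$$
By the discussion after (\ref{moment}), the entries of $\mathcal S(a+k)$ are combinations of the invariants ${\rm RT}_r(DM,\Gamma)$ of finitely many fixed links, with coefficients of size at most $r^C$.
\end{proof}

\end{document}
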